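\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\Rk}{\noindent{\bf Remark} }
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Sr}{\mathcal S}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\grd}{\nabla}

\begin{document}

\title{Uniform Stability of Riemannian Manifolds with Parallel Spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dai, Wang and Wei proved that a compact, simply connected, irreducible manifold with a parallel spinor has no nearby metric of positive scalar curvature. We show that the size of the neighborhood depends only on the dimension, and that it can be measured in the $C^0$ norm. There is an $\e(n)>0$ such that, if a cover of a compact $n$-manifold $(M,g_0)$ has a nonzero parallel spinor, then so does a cover of every metric $g$ of nonnegative scalar curvature with $e^{-\e(n)}g_0\le g\le e^{\e(n)}g_0$. On the whole of this neighborhood Perelman's $\lambda$-functional is nonpositive and bounds the energy of a spinor close to the parallel one. No constant depends on the topology, curvature, volume or diameter of $(M,g_0)$. The proof constructs harmonic spinors by induction on scales, without deformation theory, index theory or the Ricci flow.
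\end{abstract}

\section{Introduction}

A scalar flat metric on a compact manifold can be deformed to positive scalar curvature unless it is Ricci flat. Whether a Ricci flat metric can be so deformed is a basic stability question. For metrics with parallel spinors, topology sometimes gives the answer: if the index of the Dirac operator is nonzero, there is no metric of positive scalar curvature at all \cite{H,LM}. But simply connected Calabi-Yau $3$-folds and $G_2$ manifolds do carry such metrics \cite{St}. In this paper we ask how close these can come to a metric with a parallel spinor. All manifolds are connected, without boundary and of dimension $n\ge2$, and all metrics are smooth.

Dai, Wang and Wei \cite{DWW} proved that a compact, simply connected, irreducible $(M,g_0)$ with a parallel spinor has a neighborhood containing no metric of positive scalar curvature, and that the scalar flat metrics in it have parallel spinors. They combine the nonnegativity of the Lichnerowicz Laplacian (see also \cite{Wa2}) with the smoothness of the moduli space. The deformation theory was extended by Nordstr\"om \cite{N} and by Ammann, Kr\"oncke, Weiss and Witt \cite{AKWW}, and the local result is now known whenever the universal cover has a parallel spinor; see also Schick and Wraith \cite{SW}. By the work of Haslhofer \cite{Ha} and Haslhofer and M\"uller \cite{HM}, such a metric is stable under the Ricci flow and is a local maximum of Perelman's functional $\lambda(g)$, the first eigenvalue of $-4\Delta_g+S_g$. Here $S_g$ is the scalar curvature. Dahl and Kr\"oncke \cite{DK} give the equivalences among these properties. The survey \cite{K} describes the present state of the subject, and notes that parabolic smoothing allows one to use the $L^\infty$ topology.

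In all of this work the neighborhood depends on $g_0$. The arguments use bounds on the geometry of $g_0$ and the first nonzero eigenvalue of its Lichnerowicz Laplacian. They give no lower bound for the size of the neighborhood as $g_0$ collapses, or approaches an orbifold or a conifold, or as the manifold varies. Our main result is that one size works for all. We say that $g$ is {\em $\e$-close} to $g_0$ if
\[
e^{-\e}g_0\le g\le e^{\e}g_0 .
\]

\begin{theo}\label{main}
For each $n$ there is an $\e(n)>0$ with the following property. Let $(M,g_0)$ be a compact $n$-manifold, some cover of which is spin and has a nonzero parallel spinor. If $g$ is $\e(n)$-close to $g_0$, then $\lambda(g)\le0$. If $\lambda(g)=0$, and in particular if $S_g\ge0$, then $g$ is Ricci flat, and the spaces of parallel spinors of $g$ and $g_0$ on the universal cover have the same dimension.
\end{theo}

We deduce this from an inequality which holds for every metric in the neighborhood. Let $\lambda_\gamma(g)$ be the first eigenvalue of $-\gamma\Delta_g+S_g$, so that $\lambda=\lambda_4$. We identify the spinor bundles of $g$ and $g_0$ in the standard way, recalled in Section 2.

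\begin{theo}\label{ineq}
Let $0<\gamma<4n/(n-1)$. There are $\e_0,C>0$, depending only on $n$ and $\gamma$, such that the following holds. Let $(M,g_0)$ be a compact spin $n$-manifold with a unit parallel spinor $\s$, and let $g$ be $\e$-close to $g_0$, where $0<\e\le\e_0$. Then there is a smooth spinor $\psi$ with
\[
\frac1{{\rm Vol}(g)}\int_M|\psi-\s|^2\,dV_g\le C\e^2,\qquad
\frac1{{\rm Vol}(g)}\int_M|\grd^g\psi|^2\,dV_g\le -C\lambda_\gamma(g).
\]
\end{theo}

When a harmonic spinor is known to exist, its energy is related to $\lambda$ by the Lichnerowicz formula (cf.\ \cite{BO}). The point of Theorem \ref{ineq} is that the spinor is produced even when the index vanishes. Since it is close to $\s$, the type of the special geometry is also preserved.

\begin{theo}\label{hol}
The constant $\e(n)$ can be chosen so that the following also holds. Let $(M,g_0)$ be a compact $n$-manifold with holonomy contained in $G$, where $G$ is $SU(n/2)$, $Sp(n/4)$, $G_2$ $(n=7)$ or $Spin(7)$ $(n=8)$. If $g$ is $\e(n)$-close to $g_0$ and $\lambda(g)\ge0$, then the holonomy group of $g$ is conjugate to a subgroup of $G$.
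\end{theo}

Thus a metric of nonnegative scalar curvature within a universal bi-Lipschitz factor of a Calabi-Yau metric is itself Calabi-Yau.

Our method is local, and it also gives an estimate on balls. Gromov \cite[Section 3.1.3]{G} conjectured that a $C^0$ perturbation of size $\e$ raises the infimum of the scalar curvature by at most $C\e$ above its original value at a given point. Mazurowski and Yao \cite{MY} showed that in general $\e$ must be replaced by $\e^{1/2}$, and proved that version in dimension three. Lee \cite{L} proved it in all dimensions, at scales where the curvature of $g_0$ and two of its derivatives are bounded. A parallel spinor gives the linear estimate at every scale, with no curvature bound.

\begin{theo}\label{ball}
There are $\e_0,C>0$, depending only on $n$, such that the following holds. Let $(M,g_0)$ be a complete $n$-manifold, some cover of which is spin and has a nonzero parallel spinor. If a metric $g$ on $M$ is $\e$-close to $g_0$ on a $g_0$-ball $B(p,r)$, where $0<\e\le\e_0$, then
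\[
\inf_{B(p,r)}S_g\le C\e\,r^{-2}.
\]
\end{theo}

The difficulty in all these statements is that $C^0$ closeness says nothing about the spin connections. We get around it by passing to differential forms, since the exterior derivative does not depend on the metric. Tensoring with a parallel spinor to turn spinors into forms is classical \cite{Wa1}, and a similar device underlies the linear stability in \cite{Wa2,DWW}. We use it for two metrics at once. The result is an identity for the Dirac operator of $g$ whose error terms contain no derivative of $g-g_0$. From it we show that if $\s$ is within $\delta$ of a $g$-harmonic spinor on every ball up to some radius, then it is within $C(\e+\delta^2)$ on balls four times as large.

The identity is proved in Section 2, and the induction on scales is carried out in Section 3. Section 4 contains the proofs of Theorems \ref{main}--\ref{hol}, and Section 5 that of Theorem \ref{ball}. We end with some remarks on what remains open.

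\section{An integral identity}

Let $(M,g_0)$ be a complete spin $n$-manifold and $g$ a second metric on $M$. It is convenient to add Euclidean directions. Choose $k\in\{1,\dots,8\}$ so that $\nu=n+k$ is divisible by $8$, and put
\[
N=M\times\R^k .
\]
The two product metrics on $N$ are again called $g_0$ and $g$. We have $Cl_\nu={\rm End}(\Sigma)$ for a real Euclidean space $\Sigma$ of dimension $2^{\nu/2}$, on which the generators act by anticommuting skew matrices $c_1,\dots,c_\nu$ with $c_i^2=-1$ \cite{LM}.

Following Bourguignon and Gauduchon \cite{BG}, we identify the orthonormal frame bundles of $g_0$ and $g$ by the endomorphism $b=(g_0^{-1}g)^{-1/2}$. The two metrics then share a spin structure, and hence all associated bundles with their fiber metrics. Let $\Sr$ be the bundle on $M$ associated to $\Sigma$. Its pullback, also written $\Sr$, is the real spinor bundle of $N$. Given a local spin frame, let $e_i$ be the corresponding $g_0$-orthonormal frame and $f_i=be_i$ the $g$-orthonormal one, with dual frames $e^i$ and $f^i$. We write
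\[
\grd^0_i=\grd^{g_0}_{e_i},\qquad \grd_i=\grd^g_{f_i},\qquad D_0=\sum_i c_i\grd^0_i,\qquad D=\sum_i c_i\grd_i .
\]

As a representation of $Spin(n)$, the space $\Sigma\otimes\mathbb C$ is an orthogonal sum of copies of the complex spin representation. So the usual spinor bundle of $M$ is an orthogonal summand of $\Sr\otimes\mathbb C$, preserved by both connections. By taking real and imaginary parts and then projecting back, we see that it is enough to prove Theorem \ref{ineq} for $\Sr$. From now on a spinor is a section of $\Sr$ unless we say otherwise.

In this section and the next, $\s$ is a unit $g_0$-parallel spinor, so that $g_0$ is Ricci flat. We assume that $g$ is $\e$-close to $g_0$ on an open set $\Omega\subset N$, with $0<\e\le1$. Integrals of functions, and volumes $|U|$, are taken with respect to $dV_g$. In this section $C$ depends only on $n$.

\begin{prop}\label{id}
There are trilinear bundle maps $E_1,E_2,E_3$ on $\Omega$, of norm at most $C\e$, with the following property. Let $\chi$ be a smooth spinor on $\Omega$, let $\xi,\zeta\in H^1_{\rm loc}(\Omega)$, and suppose that $\chi$ or $\zeta$ has compact support. Then
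\begin{multline}\label{key}
\int\Big[\lp\s,\xi\rp\big(\lp D\chi,\zeta\rp-\lp\chi,D_0\zeta\rp\big)+\sum_i\lp c_i\chi,\zeta\rp\lp\s,\grd_i\xi\rp\Big]\\
=\int\Big[E_1(\grd\chi,\xi,\zeta)+E_2(\chi,\grd\xi,\zeta)+E_3(\chi,\xi,\grd^0\zeta)\Big].
\end{multline}
\end{prop}

\Pf For an increasing multi-index $I$, let $c_I$ be the corresponding product of the $c_i$. The matrices $2^{-\nu/4}c_I$ form an orthonormal basis of ${\rm End}(\Sigma)$. Sending them to the standard basis of $\Lambda^*\R^\nu$ gives a $Spin(\nu)$-equivariant isometry, under which left multiplication by $c_i$ becomes $e^i\wedge-\,\iota_{e_i}$. Apply it to the endomorphism $\lp\xi,\cdot\rp\chi$, once for each metric. We get
\[
\Phi(\chi,\xi)=2^{-\nu/4}\sum_I\lp\chi,c_I\xi\rp f^I,\qquad
\Phi_0(\chi,\xi)=2^{-\nu/4}\sum_I\lp\chi,c_I\xi\rp e^I .
\]
By equivariance these maps are globally defined, $\Phi$ is parallel for $g$, and $\Phi_0$ is parallel for $g_0$. Moreover
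\begin{equation}\label{fierz}
\big\lp(e^i\wedge-\,\iota_{e_i})\Phi_0(\chi,\xi),\,\Phi_0(\zeta,\s)\big\rp_{g_0}=\lp c_i\chi,\zeta\rp\lp\s,\xi\rp .
\end{equation}

Let $\alpha_j$ and $\beta_j$ be the parts of degree $j$ of $\Phi(\chi,\xi)$ and $\Phi_0(\zeta,\s)$. Consider the $(\nu-1)$-form
\[
\omega(\chi,\xi,\zeta)=\sum_{j=0}^{\nu-1}\big(\alpha_j\wedge *_{g_0}\beta_{j+1}-\beta_j\wedge *_g\,\alpha_{j+1}\big).
\]
We compute $d\alpha_j$ and $d*_g\alpha_j$ with the Levi-Civita connection of $g$, and $d\beta_j$ and $d*_{g_0}\beta_j$ with that of $g_0$. Since $\grd^0\s=0$, the Leibniz rule gives
\begin{equation}\label{dom}
d\omega=\sum_if^i\wedge\big[\omega(\grd_i\chi,\xi,\zeta)+\omega(\chi,\grd_i\xi,\zeta)\big]+\sum_ie^i\wedge\omega(\chi,\xi,\grd^0_i\zeta).
\end{equation}
The rest is pointwise algebra. If $b$ is the identity at a point, then by (\ref{fierz}) we have $e^i\wedge\omega(\chi,\xi,\zeta)=\lp c_i\chi,\zeta\rp\lp\s,\xi\rp\,dV_{g_0}$ there. In general $|f^i-e^i|\le C\e$. Hence both $e^i\wedge\omega(\chi,\xi,\zeta)$ and $f^i\wedge\omega(\chi,\xi,\zeta)$ differ from $\lp c_i\chi,\zeta\rp\lp\s,\xi\rp\,dV_g$ by trilinear expressions of norm at most $C\e$. Insert this in (\ref{dom}), and note that $\sum_i\lp c_i\chi,\grd^0_i\zeta\rp=-\lp\chi,D_0\zeta\rp$. The form $\omega$ is of class $W^{1,1}$ and has compact support, so $\int d\omega=0$. This is (\ref{key}). \qed

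We will take for $\xi$ the normalization of a spinor $\psi$ near $\s$. Fix a smooth positive function $h$ on $[0,\infty)$ which is constant near $0$, equals $1/t$ for $t\ge1/2$, and satisfies $th(t)\le1$.

\begin{lem}\label{norm}
Let $\psi\in H^1_{\rm loc}$, $\xi=h(|\psi|)\psi$ and $u=\min(|\psi-\s|,1)$. Then
\[
|\xi|\le1,\qquad|\grd\xi|\le C|\grd\psi|,\qquad|1-\lp\s,\xi\rp|\le Cu^2,\qquad|\lp\s,\grd\xi\rp|\le Cu|\grd\psi| .
\]
\end{lem}

\Pf The first two bounds are clear, and they imply the other two where $u\ge1/2$. Where $u<1/2$ we have $|\psi|>1/2$, so $|\xi|=1$, $\lp\xi,\grd\xi\rp=0$ and $|\xi-\s|\le2u$. Then $1-\lp\s,\xi\rp=\frac12|\xi-\s|^2$ and $\lp\s,\grd\xi\rp=\lp\s-\xi,\grd\xi\rp$. \qed

\section{The local approximation theorem}

Balls are open $g_0$-balls in $N$, and $aB$ is the concentric ball with $a$ times the radius of $B$. Because of the Euclidean factor, a ball contained in $B$ has radius at most that of $B$. We use the averaged norms $\|\eta\|_{p,B}=(|B|^{-1}\int_B|\eta|^p)^{1/p}$. A spinor is {\em $g$-harmonic} if $D\psi=0$, and we put
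\[
[\eta]_B=\min\{\|\eta-\psi\|_{2,B}:\ \psi\in L^2(B),\ D\psi=0\}.
\]
By elliptic regularity, the $g$-harmonic spinors in $L^2(B)$ form the orthogonal complement of $DC_c^\infty(B)$. Therefore
\begin{equation}\label{dual}
[\eta]_B=\sup\Big\{\frac1{|B|}\int_B\lp D\chi,\eta\rp:\ \chi\in C_c^\infty(B),\ \|D\chi\|_{2,B}\le1\Big\}.
\end{equation}

The curvature of $g$ enters only through the condition
\begin{equation}\label{H}
\|\grd\chi\|_{L^2}\le K\|D\chi\|_{L^2}\qquad\mbox{for all }\chi\in C_c^\infty(\Omega).
\end{equation}
If $S_g\ge0$ on $\Omega$, this holds with $K=1$ by the Lichnerowicz formula $D^2=\grd^*\grd+S_g/4$.

\begin{theo}\label{local}
For each $K\ge1$ there are $\e_1,C>0$, depending only on $n$ and $K$, such that the following holds. If $g$ is $\e$-close to $g_0$ on $\Omega=B(x,2r)$, where $\e\le\e_1$, and (\ref{H}) holds, then
\[
[\s]_{B(x,r)}\le C\e .
\]
\end{theo}

In the rest of this section we assume (\ref{H}), and all constants depend only on $n$ and $K$. The statements are invariant under a common rescaling of $g$ and $g_0$. Put $q=2\nu/(\nu-2)$, so that $\frac1q+\frac1\nu+\frac12=1$.

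We first collect the standard estimates that we need. Since $g_0$ is complete and Ricci flat, the Bishop-Gromov inequality gives $|aB|\le Ca^\nu|B|$ when $a\ge1$ and $aB\subset\Omega$. Let $B\subset\Omega$ have radius $r$. For functions $v\in H^1_0(B)$, Saloff-Coste's Sobolev inequality \cite[Theorem 3.1]{SC} reads $\|v\|_{q,B}\le C(r\|dv\|_{2,B}+\|v\|_{2,B})$. Integration along lines in $\R^k$ gives $\|v\|_{2,B}\le2r\|dv\|_{2,B}$. Together with Kato's inequality and (\ref{H}), these give
\begin{equation}\label{sob}
\|\chi\|_{q,B}+r\|\grd\chi\|_{2,B}\le Cr\|D\chi\|_{2,B},\qquad\chi\in H^1_0(B).
\end{equation}
The same holds for $\grd^0$ and $D_0$. If $2B\subset\Omega$ and $\psi,D\psi\in L^2(2B)$, then $\psi\in H^1_{\rm loc}(2B)$, and (\ref{sob}) applied to a cutoff of $\psi$ gives
\begin{equation}\label{cac}
\|\psi\|_{q,B}+r\|\grd\psi\|_{2,B}\le C\big(\|\psi\|_{2,2B}+r\|D\psi\|_{2,2B}\big).
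\end{equation}
Finally, by Moser iteration, a locally Lipschitz function $v\ge0$ which is weakly subharmonic on $2B\subset\Omega$, for either metric, satisfies
\begin{equation}\label{mv}
\sup_Bv\le C\|v\|_{2,2B};
\end{equation}
see \cite{SC}. This applies to $v=|\zeta|$ when $D_0\zeta=0$.

Condition (\ref{H}) does not make the length of a $g$-harmonic spinor subharmonic. The next two lemmas provide a substitute for (\ref{mv}), by comparison with $g_0$-harmonic spinors.

\begin{lem}\label{approx}
Suppose that $2B\subset\Omega$, $\e\le\delta\le1$ and $[\s]_{2B}\le\delta$. For every $g$-harmonic $\chi\in L^2(2B)$ there is a spinor $\chi_0$ on $B$ with $D_0\chi_0=0$ and
\[
\|\chi-\chi_0\|_{2,B}\le C\delta^{2/\nu^2}\|\chi\|_{2,2B}.
\]
\end{lem}

\Pf Assume that $B$ has radius $1$ and that $\|\chi\|_{2,2B}=1$. Choose a $g$-harmonic $\psi$ with $\|\psi-\s\|_{2,2B}\le\delta$, and define $\xi$ and $u$ as in Lemma \ref{norm}. By (\ref{cac}), and since $u\le1$,
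\[
\|\chi\|_{q,B}+\|\grd\chi\|_{2,B}+\|\grd\psi\|_{2,B}\le C,\qquad\|u\|_{\nu,B}\le C\delta^{2/\nu}.
\]
Let $\zeta\in C_c^\infty(B)$ with $\|D_0\zeta\|_{2,B}\le1$. Then $\|\zeta\|_{2,B}+\|\grd^0\zeta\|_{2,B}\le C$. For $L\ge1$ put $\zeta_L=\min(1,L/|\zeta|)\zeta$. We have $|\zeta_L|\le L$ and $|\grd^0\zeta_L|\le|\grd^0\zeta|$, and $\zeta_L=\zeta$ outside a set of volume at most $CL^{-2}|B|$. H\"older's inequality with exponents $q,\nu,2$ gives
\[
\frac1{|B|}\Big|\int\lp\chi,D_0(\zeta-\zeta_L)\rp\Big|\le CL^{-2/\nu}.
\]
Now apply (\ref{key}) to $\chi,\xi,\zeta_L$. Since $D\chi=0$, Lemma \ref{norm} gives
\begin{align*}
\Big|\int\lp\chi,D_0\zeta_L\rp\Big|
&\le C\int_B(u+\e)|\chi|\big(|\grd^0\zeta|+L|\grd\psi|\big)+C\e L\int_B|\grd\chi|\\
&\le CL\delta^{2/\nu}|B| .
\end{align*}
With $L=\delta^{-1/\nu}$ we obtain $|\int\lp\chi,D_0\zeta\rp|\le C\delta^{2/\nu^2}|B|$. Replacing $dV_g$ by $dV_{g_0}$ changes this integral by at most $C\e|B|$. The lemma follows from the analogue of (\ref{dual}) for $g_0$. \qed

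The next proof is a good-$\lambda$ argument of the kind introduced by Caffarelli and Peral \cite{CP} and developed by Shen \cite{Sh}. We give the details to show how the constants depend on the data.

\begin{lem}\label{high}
There is a $\delta_1\in(0,1]$, depending only on $n$ and $K$, with the following property. Suppose that $2B\subset\Omega$, $\e\le\delta_1$, and $[\s]_{B'}\le\delta_1$ for all balls $B'\subset2B$. If $\eta\in L^2(2B)$ satisfies $[\eta]_{B'}\le\tau$ for all balls $B'\subset2B$, then
\[
\|\eta\|_{2\nu,B}\le C\big(\|\eta\|_{2,2B}+\tau\big).
\]
\end{lem}

\Pf Assume that $B=B(x,1)$ and $\|\eta\|_{2,2B}+\tau=1$. Put $\vartheta=\delta_1^{2/\nu^2}$. Until $\delta_1$ is chosen, no constant depends on it.

Suppose that $4B'\subset2B$. Project $\eta$ orthogonally onto the $g$-harmonic spinors on $4B'$, and apply Lemma \ref{approx} to the projection. We get a spinor $\zeta$ on $2B'$ with $D_0\zeta=0$ and
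\begin{equation}\label{split}
\|\eta-\zeta\|_{2,2B'}\le C\big(1+\vartheta\|\eta\|_{2,4B'}\big),\qquad
\sup_{B'}|\zeta|\le C_1\big(1+\|\eta\|_{2,4B'}\big).
\end{equation}
The second bound follows from the first and (\ref{mv}). We may assume $C_1\ge1$. Put $A=4C_1$.

By volume comparison, $\|\eta\|_{2,B(y,s)}\le C_0s^{-\nu/2}$ for $y\in B(x,3/2)$ and $s\le1/2$. Define
\[
s(\ell)=(C_0/\ell)^{2/\nu},\qquad I(\ell,t)=\frac1{|2B|}\int_{B(x,t)\cap\{|\eta|>\ell\}}|\eta|^2 .
\]
We claim that if $\ell\ge1$, $s(\ell)\le1/40$ and $t\le3/2$, then
\begin{equation}\label{good}
I(A\ell,t)\le C_2(\ell^{-2}+\vartheta^2)\,I\big(\ell/2,\,t+s(\ell)\big).
\end{equation}

Let $y\in B(x,t)$ be a Lebesgue point of $|\eta|^2$ with $|\eta(y)|>A\ell$. There is a largest $s_y\in(0,1/2]$ with $\|\eta\|_{2,B(y,s_y)}=\ell$. It satisfies $s_y\le s(\ell)$, and $\|\eta\|_{2,B(y,s)}\le\ell$ for $s_y\le s\le1/2$. By Vitali's lemma there are disjoint balls $B_j$ among the $B(y,s_y)$ such that the $5B_j$ cover all these points $y$. Apply (\ref{split}) with $B'=5B_j$, noting that $\|\eta\|_{2,20B_j}\le\ell$. On $5B_j$ we have $|\zeta|\le A\ell/2$, so $|\eta|\le2|\eta-\zeta|$ wherever $|\eta|>A\ell$. Thus
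\[
\int_{5B_j\cap\{|\eta|>A\ell\}}|\eta|^2\le C(\ell^{-2}+\vartheta^2)\,\ell^2|B_j| .
\]
On the other hand $\ell^2|B_j|=\int_{B_j}|\eta|^2$, and so
\[
\frac34\,\ell^2|B_j|\le\int_{B_j\cap\{|\eta|>\ell/2\}}|\eta|^2 .
\]
Summing over $j$ proves (\ref{good}).

Let $\ell_j=(2A)^j\ell_0$. Choose $\ell_0\ge1$ large and $\delta_1$ small, so that
\[
\sum_{j\ge0}s(\ell_j)\le\frac1{40},\qquad C_2(\ell_0^{-2}+\vartheta^2)\le(2A)^{-2\nu}.
\]
Put $t_j=1+\sum_{i\ge j}s(\ell_i)$ and $J_j=I(\ell_j/2,t_j)$. Then $J_0\le1$, and (\ref{good}) gives $J_{j+1}\le(2A)^{-2\nu}J_j$. Hence
\[
\frac1{|2B|}\int_B|\eta|^{2\nu}\le\ell_0^{2\nu}+\sum_{j\ge0}\ell_{j+1}^{2\nu-2}J_j\le C .
\]
\qed

We come to the main step. One application of (\ref{key}) only shows that an error $\delta$ is reproduced up to a constant, because $\grd\psi$ is bounded but need not be small. We therefore apply it twice. The first application produces a spinor much closer to $\s$, with bounded energy. The second uses that spinor to define $\xi$.

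\begin{prop}\label{improve}
Suppose that $4B\subset\Omega$, $\e\le\delta_1$, and $[\s]_{B'}\le\delta\le\delta_1$ for all balls $B'\subset4B$. Then
\[
[\s]_B\le C(\e+\delta^2).
\]
\end{prop}

\Pf Assume that $B$ has radius $1$. Choose a $g$-harmonic $\psi$ with $\|\psi-\s\|_{2,4B}\le\delta$. For all $B'\subset4B$ we have $[\psi-\s]_{B'}=[\s]_{B'}\le\delta$. So Lemma \ref{high} and (\ref{cac}) give
\[
\|\psi-\s\|_{2\nu,2B}\le C\delta,\qquad\|\grd\psi\|_{2,2B}\le C .
\]
Let $\xi=h(|\psi|)\psi$ and $a=\lp\s,\xi\rp$. By Lemma \ref{norm},
\begin{equation}\label{quad}
\|1-a\|_{\nu,2B}\le C\delta^2 .
\end{equation}

Take $\zeta=\s$ in (\ref{key}). The terms with $D_0\zeta$ and $\grd^0\zeta$ vanish, and what remains has the form
\begin{equation}\label{FG}
\int\lp D\chi,a\s\rp=\int\lp\grd\chi,G\rp+\int\lp\chi,F\rp,\qquad\chi\in C_c^\infty(2B).
\end{equation}
Here $F$ and $G$ do not depend on $\chi$, and $|G|\le C\e$, $|F|\le C|\grd\psi|$. By (\ref{H}), the map $D\chi\mapsto\int\lp\grd\chi,G\rp$ is well defined and bounded on $DC_c^\infty(2B)\subset L^2(2B)$. The Riesz representation theorem gives a spinor $\eta$ with $\|\eta\|_{2,2B}\le C\e$ and
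\begin{equation}\label{eta}
\int\lp D\chi,\eta\rp=\int\lp\grd\chi,G\rp,\qquad\chi\in C_c^\infty(2B).
\end{equation}
The bound on $G$ is pointwise. So (\ref{eta}), (\ref{H}) and (\ref{dual}) show that $[\eta]_{B'}\le C\e$ for every ball $B'\subset2B$. By Lemma \ref{high} again, $\|\eta\|_{2\nu,B}\le C\e$.

Put $\psi'=a\s-\eta$. By (\ref{FG}) and (\ref{eta}), $D\psi'=F$ weakly on $2B$. From (\ref{cac}) and (\ref{quad}) we get
\[
\|\grd\psi'\|_{2,B}\le C,\qquad\|\psi'-\s\|_{\nu,B}\le C(\e+\delta^2).
\]

Now let $\chi\in C_c^\infty(B)$ with $\|D\chi\|_{2,B}\le1$. By (\ref{sob}), $\|\chi\|_{q,B}+\|\grd\chi\|_{2,B}\le C$. Apply (\ref{key}) with $\zeta=\s$ and with $h(|\psi'|)\psi'$ in place of $\xi$. Lemma \ref{norm} and H\"older's inequality give
\[
\Big|\int\lp D\chi,\s\rp\Big|\le C\int_B\big(|\psi'-\s|+\e\big)\big(|\grd\chi|+|\chi||\grd\psi'|\big)\le C(\e+\delta^2)|B| .
\]
In view of (\ref{dual}), this proves the proposition. \qed

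To pass to larger balls we use a partition of unity.

\begin{lem}\label{glue}
Let $\chi\in C_c^\infty(\Omega)$, and suppose that the open $s$-neighborhood $U$ of ${\rm supp}\,\chi$ lies in $\Omega$. If $[\s]_{B(z,s)}\le\tau$ for all $z\in{\rm supp}\,\chi$, then
\[
\Big|\int\lp D\chi,\s\rp\Big|\le C\tau|U|^{1/2}\big(\|D\chi\|_{L^2}+s^{-1}\|\chi\|_{L^2}\big).
\]
Here $C$ depends only on $n$, and (\ref{H}) is not needed.
\end{lem}

\Pf Let $\{z_j\}$ be a maximal $s/2$-separated subset of ${\rm supp}\,\chi$. By volume comparison for $g_0$, no point lies in more than $C$ of the balls $B_j=B(z_j,s)$. Put $v_j=(3s/4-d(\cdot,z_j))_+$ and $\theta_j=v_j/\sum_iv_i$. On ${\rm supp}\,\chi$ we have $\sum_i v_i\ge s/4$, so $|d\theta_j|\le C/s$ there. Since $\theta_j\chi\in H^1_0(B_j)$, (\ref{dual}) gives
\[
\Big|\int\lp D(\theta_j\chi),\s\rp\Big|\le C\tau|B_j|^{1/2}\big(\|D\chi\|_{L^2(B_j)}+s^{-1}\|\chi\|_{L^2(B_j)}\big).
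\]
Sum over $j$ and use the Cauchy-Schwarz inequality. \qed

\noindent{\bf Proof of Theorem \ref{local}:} Call a ball $B(y,s)$ {\em admissible} if $d(x,y)+2s\le2r$. Let $\mu(\rho)$ be the supremum of $[\s]_B$ over the admissible balls of radius at most $\rho$. Integrating by parts in (\ref{dual}) and using (\ref{sob}), we find $\mu(\rho)\le C\rho\sup_\Omega|D\s|$. The supremum is finite because $g$ is smooth and $\overline\Omega$ is compact. Hence $\mu(\rho)\to0$ as $\rho\to0$. The rate depends on $g$, but it only decides where the induction starts.

We claim that if $\e\le\delta_1$ and $\mu(\rho)\le\delta_1$, then
\begin{equation}\label{step}
\mu(4\rho)\le C_3\big(\e+\mu(\rho)^2\big).
\end{equation}
Let $B=B(y,s)$ be admissible with $s\le4\rho$, and let $z\in B$. Any ball $B(z',s')\subset B(z,s/4)$ has $s'\le s/4\le\rho$. It is admissible, since
\[
d(x,z')+2s'\le d(x,y)+s+\frac s4+\frac s2\le2r .
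\]
So Proposition \ref{improve} gives $[\s]_{B(z,s/16)}\le C(\e+\mu(\rho)^2)$. For $\chi\in C_c^\infty(B)$, apply Lemma \ref{glue} at the scale $s/16$. We have $U\subset2B$, and $\|\chi\|_{L^2}\le Cs\|D\chi\|_{L^2}$ by (\ref{sob}). By (\ref{dual}) we get $[\s]_B\le C_3(\e+\mu(\rho)^2)$, which is (\ref{step}).

We may assume $C_3\ge1$. Choose $\e_1$ with $2C_3\e_1\le\delta_1$ and $4C_3^2\e_1\le1$. By (\ref{step}), the inequality $\mu(\rho)\le2C_3\e$ implies $\mu(4\rho)\le2C_3\e$. It holds for small $\rho$, hence for all $\rho$. Since $B(x,r)$ is admissible, the theorem follows. \qed

\section{The uniform stability theorem}

Let $M$ now be compact, and let $D_M$ be the Dirac operator of $g$ on $\Sr\to M$. We first show how a lower bound for $\lambda_\gamma$ leads to (\ref{H}). The range of $\gamma$ comes from the refined Kato inequality (cf.\ \cite{CGH}).

\begin{lem}\label{kato}
Let $0<\gamma<4n/(n-1)$ and $\lambda_\gamma(g)\ge-\kappa$, where $\kappa>0$. There is a $K_0=K_0(n,\gamma)\ge1$ such that every smooth spinor $\chi$ on $M$ satisfies
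\[
\|\grd\chi\|^2_{L^2}\le K_0^2\big(\|D_M\chi\|_{L^2}^2+\kappa\|\chi\|_{L^2}^2\big).
\]
\end{lem}

\Pf Put $T_i=\grd_i\chi+\frac1nc_iD_M\chi$ for $1\le i\le n$. Then $|T|\le|\grd\chi|$ and $\sum_ic_iT_i=0$. The latter gives $|T_1|^2\le(n-1)\sum_{i\ge2}|T_i|^2$, that is, $|T_1|^2\le\frac{n-1}n|T|^2$. Choosing $f_1$ in the direction of the gradient of $|\chi|$, we get
\[
\big|d|\chi|\big|\le\sqrt{\tfrac{n-1}n}\,|\grd\chi|+\tfrac1n|D_M\chi|
\]
almost everywhere. By the Lichnerowicz formula and the hypothesis, applied to the function $|\chi|$,
\[
\|\grd\chi\|^2=\|D_M\chi\|^2-\frac14\int_MS_g|\chi|^2\le\|D_M\chi\|^2+\frac\gamma4\big\|d|\chi|\big\|^2+\frac\kappa4\|\chi\|^2 .
\]
Hence $\|\grd\chi\|\le t\|\grd\chi\|+2\|D_M\chi\|+\sqrt\kappa\,\|\chi\|$, where $t=\sqrt{\gamma(n-1)/(4n)}<1$. We can take $K_0=3/(1-t)$. \qed

\noindent{\bf Proof of Theorem \ref{ineq}:} Let $\kappa>0$ be any number with $\lambda_\gamma(g)\ge-\kappa$. We claim that, for all smooth spinors $\chi$ on $M$,
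\begin{equation}\label{glob}
\frac1{{\rm Vol}(g)}\Big|\int_M\lp D_M\chi,\s\rp\Big|\le C\e\big(\|D_M\chi\|_{2,M}+\sqrt\kappa\,\|\chi\|_{2,M}\big).
\end{equation}
To prove this we rescale both metrics so that $\kappa=1$. On $N$ we have $D=D_M+\sum_{i>n}c_i\partial_i$, and the two terms anticommute. So a compactly supported smooth spinor $\varphi$ on $N$ satisfies
\[
\|D\varphi\|_{L^2}^2=\|D_M\varphi\|_{L^2}^2+\|\partial\varphi\|_{L^2}^2,
\]
where $\partial$ is the derivative along $\R^k$. If $\varphi$ is supported in a ball of radius $2$, then $\|\varphi\|_{L^2}\le4\|\partial\varphi\|_{L^2}$. Lemma \ref{kato}, applied on each slice, then gives
\[
\|\grd\varphi\|_{L^2}^2\le K_0^2\big(\|D_M\varphi\|_{L^2}^2+\|\varphi\|_{L^2}^2\big)+\|\partial\varphi\|_{L^2}^2\le17K_0^2\|D\varphi\|_{L^2}^2 .
\]
Thus (\ref{H}) holds with $K=5K_0$ on every ball of radius $2$. If $\e_0\le\e_1(n,K)$, Theorem \ref{local} gives $[\s]_B\le C\e$ for every unit ball $B\subset N$.

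Fix a smooth function $\theta$ of integral $1$, compactly supported in the unit ball of $\R^k$. Apply Lemma \ref{glue} to $\theta\chi$, with $\Omega=N$ and $s=1$. We have $|U|\le C\,{\rm Vol}(g)$, and $\int_N\lp D(\theta\chi),\s\rp=\int_M\lp D_M\chi,\s\rp$ because $\int\partial_i\theta=0$. This proves (\ref{glob}).

Return to the original scale. Let $\psi$ be the orthogonal projection of $\s$ onto the sum of the eigenspaces of $D_M$ with eigenvalues in $[-\sqrt\kappa,\sqrt\kappa]$. There is a smooth $\chi$ with $D_M\chi=\s-\psi$ and $\sqrt\kappa\,\|\chi\|_{2,M}\le\|\s-\psi\|_{2,M}$. For this $\chi$ the left side of (\ref{glob}) is $\|\s-\psi\|_{2,M}^2$. Also $\|\psi\|_{2,M}\le1$ and $\|D_M\psi\|_{2,M}\le\sqrt\kappa$. So (\ref{glob}) and Lemma \ref{kato} give
\[
\|\s-\psi\|_{2,M}\le2C\e,\qquad\|\grd\psi\|_{2,M}^2\le2K_0^2\kappa .
\]
We take $\e_0$ so small that $2C\e_0<1$. Then $\psi\ne0$.

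If $\lambda_\gamma(g)<0$, take $\kappa=-\lambda_\gamma(g)$, and we are done. If $\lambda_\gamma(g)\ge0$, every $\kappa>0$ is allowed. The spectrum of $D_M$ is discrete, so $\psi$ is independent of $\kappa$ for small $\kappa$, and it follows that $\grd\psi=0$. Then $g$ is Ricci flat and $\lambda_\gamma(g)=0$, so the conclusion holds in this case too. \qed

In the next two proofs we use the usual complex spinors, and we apply Theorem \ref{ineq} with $\gamma=4$.

\medskip
\noindent{\bf Proof of Theorem \ref{main}:} Choose $\e(n)\le\e_0$ with $C\e(n)^2<1$. Let $p(g)$ be the dimension of the space of $g$-parallel spinors on the universal cover. The metric $g_0$ is Ricci flat. By the theorems of Cheeger and Gromoll \cite{CG} and Fischer and Wolf \cite[Theorem 4.5]{FW}, $(M,g_0)$ has a finite Riemannian cover $M'=T\times X$, where $T$ is a flat torus and $X$ is compact and simply connected. The universal cover is spin, so $X$ is spin. The parallel spinors on the universal cover are invariant under the Euclidean translations. They therefore all descend to $M'$, if we give $T$ its translation invariant spin structure.

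A positive first eigenfunction lifts to a positive eigenfunction, so $\lambda(g)$ is the same on $M$ and on $M'$. Theorem \ref{ineq} on $M'$ gives $\lambda(g)\le0$. Since $S_g\ge0$ implies $\lambda(g)\ge0$, it remains to consider the case $\lambda(g)=0$. Then every unit $g_0$-parallel spinor on $M'$ has averaged $L^2$ distance less than $1$ from the space of $g$-parallel spinors. The orthogonal projection from the first space to the second is thus injective. Hence $p(g)\ge p(g_0)>0$, and $g$ is Ricci flat. Exchanging the roles of $g$ and $g_0$ gives $p(g_0)\ge p(g)$. \qed

\noindent{\bf Proof of Theorem \ref{hol}:} The group $G$ is simply connected, so it lifts to $Spin(n)$, and the holonomy reduction gives $M$ a spin structure. The lift is the stabilizer of a pair $(s_1,s_2)$ of unit spinors, possibly equal; see \cite[IV.9--10]{LM} and \cite{Wa1}. For $G_2$ and $Spin(7)$ one takes a real spinor, chiral in the second case. For $SU(n/2)$ one takes $1\in\Lambda^{0,*}$, and for $Sp(n/4)$ one adds the normalized conjugate of the complex symplectic form. By the slice theorem for compact groups \cite[II.5]{Br}, there is a $\delta_G>0$ such that the stabilizer of any pair within $\delta_G$ of $(s_1,s_2)$ is conjugate to a subgroup of $G$.

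Let $\s_1,\s_2$ be the $g_0$-parallel spinors defined by $s_1,s_2$. Since $\lambda(g)\ge0$, Theorem \ref{ineq} gives $g$-parallel spinors $\psi_1,\psi_2$ such that $\sum_j|\psi_j-\s_j|^2\le2C\e(n)^2$ at some point. The holonomy of the spin connection of $g$ at this point fixes both $\psi_j$, and it maps onto the holonomy group of $g$. There are only finitely many $G$ in each dimension, so we can arrange that $2C\e(n)^2<\delta_G^2$ for all of them. \qed

\section{The scalar curvature estimate on balls}

\noindent{\bf Proof of Theorem \ref{ball}:} Passing to the cover, we may assume that $M$ is spin and has a unit parallel spinor $\s$. Put $\kappa=\frac14\inf_{B(p,r)}S_g$. There is nothing to prove unless $\kappa>0$. Let $B\subset N$ be the ball of radius $r/4$ about $(p,0)$. Then (\ref{H}) holds on $4B$ with $K=1$. By Theorem \ref{local} there is a $g$-harmonic $\psi$ on $2B$ with $\|\psi-\s\|_{2,2B}\le C\e$.

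The function $v=|\psi|$ satisfies $\|v-1\|_{2,2B}\le C\e$. By the Lichnerowicz formula and Kato's inequality, $\Delta_gv\ge\kappa v$ weakly. Applying (\ref{mv}) to $(v-1)_+$, we get $L:=\sup_Bv\le1+C\e$.

Let $Q(w,\theta)=\int_B(\lp dw,d\theta\rp_g+\kappa w\theta)$. Define $w\in H^1_0(B)$ by
\[
Q(w,\theta)=\kappa\int_B\theta\qquad\mbox{for all }\theta\in H^1_0(B).
\]
The function $z=v-L(1-w)$ satisfies $Q(z,\theta)=Q(v,\theta)\le0$ for all nonnegative $\theta\in H^1_0(B)$. Since $z\le Lw$, we can take $\theta=z_+$, and we find $v\le L(1-w)$. Averaging over $B$ gives $\int_Bw\le C\e|B|$.

Finally let $\theta\in H^1_0(B)$ be a cutoff with $0\le\theta\le1$, $\theta=1$ on $\frac12B$ and $|d\theta|\le C/r$. Then
\[
\kappa^2\Big(\int_B\theta\Big)^2=Q(w,\theta)^2\le Q(w,w)\,Q(\theta,\theta)\le C\kappa\e\,(r^{-2}+\kappa)|B|^2 .
\]
By volume comparison, $\kappa\le C\e(r^{-2}+\kappa)$. If $C\e_0\le1/2$, this gives $\kappa\le2C\e r^{-2}$. \qed

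\Rk The order $\e r^{-2}$ cannot be improved. On the unit ball of $\R^n$, the round metric $(1+\e|x|^2/2)^{-2}\sum dx_i^2$ is $\e$-close to the Euclidean metric and has scalar curvature $2n(n-1)\e$.

\section{Remarks on the size of the neighborhood}

For a compact $n$-manifold $M$, let $\mathcal P$ be the set of metrics whose universal cover has a nonzero parallel spinor. Theorem \ref{main} says that a metric outside $\mathcal P$ with $\lambda\ge0$ is not $\e(n)$-close to any member of $\mathcal P$, however degenerate. In particular $\mathcal P$ is open and closed in $\{\lambda\ge0\}$ for the $C^0$ topology. Dai, Wang and Wei asked whether every Ricci flat metric on a compact Calabi-Yau manifold is K\"ahler. We do not answer this, but by Theorem \ref{hol} a counterexample must stay at a distance at least $\e(n)$ from all the Calabi-Yau metrics. We have not computed $\e(n)$. By \cite{St}, its best value is finite in dimensions $6$ and $7$.

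For $n\ge3$, Theorem \ref{main} recovers the result of \cite{DWW} that $g_0$ is a local maximum of the Yamabe invariant. Indeed, the normalized first eigenfunction $u_g$ of the conformal Laplacian tends uniformly to $1$ as $g\to g_0$ smoothly. So $u_g^{4/(n-2)}g$ is eventually $\e(n)$-close to $g_0$, and its scalar curvature has the sign of the Yamabe invariant of $g$. The neighborhood obtained in this way still depends on $g_0$. The conformal Laplacian corresponds to $\gamma=4(n-1)/(n-2)$, which lies outside the range of Lemma \ref{kato}, and our argument leaves the following open.

\medskip
\noindent{\bf Question}: Is there an $\e>0$, depending only on $n$, such that every metric which is $\e$-close to a member of $\mathcal P$ has nonpositive Yamabe invariant?

\end{document}
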